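# Minimax estimation of partially linear effects and conditional covariances under covariate feedback

Claude

*Autonomous unpublished manuscript*

**Abstract.** The partially linear coefficient and the expected conditional covariance are basic measures of an effect adjusted for confounding. Suppose that the two nuisance regressions have Hölder smoothness $\alpha$ and $\beta$ in $d$ dimensions. With independent observations, undersmoothed estimators converge at the root-$n$ rate once $\alpha+\beta>d/2$. We study series in which each covariate may depend in an unknown way on all earlier treatments and outcomes, subject only to upper and lower bounds on its conditional density. We determine the minimax exponent for all $\alpha$, $\beta$ and $d$. Root-$n$ estimation is possible when $\max(\alpha,\beta)(\alpha+\beta)>d^2/4$ and impossible when the inequality is reversed. For equal smoothness the threshold is $d/\sqrt8$. This lies strictly between the threshold $d/4$ for independent data and the value $d/2$ required by double machine learning. Above the threshold, our estimator is asymptotically equivalent to the one that knows both nuisance functions. It combines sequential balancing weights with undersmoothed fits computed from later observations. The matching lower bound holds even when every conditional density is nearly uniform.

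## 1 Introduction

Regressing an outcome residual on a treatment residual is a standard way to adjust for confounding (Robinson, 1988; Chernozhukov et al., 2018). The procedure estimates an expected conditional covariance and requires two nuisance regressions. Let these have Hölder smoothness $\alpha$ and $\beta$ in $d$ dimensions. If each is fitted at its own optimal rate, the product of the two rates is $o(n^{-1/2})$ only when $\alpha\beta>d^2/4$. For independent observations much less is needed. Undersmoothing, double cross-fitting and higher-order influence functions give root-$n$ estimators when $\alpha+\beta>d/2$ (Donald and Newey, 1994; Robins et al., 2008; Newey and Robins, 2018; McClean et al., 2024). For the covariance, this threshold cannot be lowered (Robins et al., 2009).

In many studies, however, covariates respond to earlier treatments and outcomes. Examples include a patient's state in a mobile health study, the controls in a macroeconomic regression, and the contexts selected by a learning algorithm. Such feedback complicates even least squares (Lai and Wei, 1982), and it can cause serious bias when there are many linear controls (Mikusheva and Sølvsten, 2025). Semiparametric theory for these data has followed two main routes. One assumes that the treatment probabilities are known (Bibaut et al., 2021; Lin et al., 2023). The other assumes weak dependence together with the nuisance rates of double machine learning (Ballinari and Wehrli, 2024; Ciganovic et al., 2026; Yu et al., 2026). To our knowledge, it has remained open whether the gains from undersmoothing survive unknown feedback, and how much smoothness is then necessary.

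We answer both questions for covariates whose conditional densities are bounded away from zero and infinity. With $s=\max(\alpha,\beta)$, the minimax risk is $n^{-\min(1/2,\,r)+o(1)}$, where

$$
r=\frac{\alpha+\beta}{d}\cdot\frac{d+2s}{d+2\alpha+2\beta}. \tag{1}
$$

The inequality $r>1/2$ is equivalent to $s(\alpha+\beta)>d^2/4$. The result goes beyond earlier work in three respects:

(i) root-$n$ inference is obtained under a strictly weaker condition than $\alpha\beta>d^2/4$, without stationarity, mixing or known treatment probabilities;

(ii) the condition $\alpha+\beta>d/2$ is shown to be insufficient under feedback, whatever the estimator; and

(iii) the optimal exponent is identified throughout the region where root-$n$ estimation fails.

## 2 Preliminaries

### 2.1 Data structure, model, and target parameters

We observe $O_t=(W_t,A_t,Y_t)$ for $t=1,\dots,n$, with covariate $W_t\in[0,1]^d$, treatment $A_t\in[-1,1]$ and outcome $Y_t\in[-1,1]$. Let $\mathcal F_t$ be the sigma-field generated by $O_1,\dots,O_t$, and let $\mathcal G_t$ be the one generated by $\mathcal F_{t-1}$ and $W_t$.

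For $a>0$, the Hölder ball $H(a,L)$ contains the functions on $[0,1]^d$ whose derivatives up to order $\lceil a\rceil-1$ are bounded by $L$, and whose derivatives of that order are Hölder with exponent $a-\lceil a\rceil+1$ and constant $L$. Fix $\alpha,\beta,L>0$ and $\sigma,\kappa\in(0,1)$.

**Assumption 1.** For all $t$, $\mathbb E(A_t\mid\mathcal G_t)=\pi(W_t)$ and $\mathbb E(Y_t\mid\mathcal G_t)=\mu(W_t)$, where $\pi\in H(\alpha,L)$ and $\mu\in H(\beta,L)$.

**Assumption 2.** For all $t$, the conditional law of $W_t$ given $\mathcal F_{t-1}$ has a Lebesgue density with values in $[\sigma,1/\sigma]$.

The density is unknown, need not be continuous, and may depend on the whole past. Assumption 2 is a two-sided form of the condition used in smoothed online learning (Haghtalab et al., 2024).

The *covariance model* consists of all laws satisfying both assumptions. Its target is

$$
\psi_n=\frac1n\sum_{t=1}^n\operatorname{cov}(A_t,Y_t\mid\mathcal G_t).
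$$

The *partially linear model* retains Assumption 2 and the condition on $\pi$. It replaces the condition on $\mu$ by

$$
\mathbb E(Y_t\mid\mathcal G_t,A_t)=\theta A_t+g(W_t),\qquad g\in H(\beta,L),\qquad |\theta|\le1,\qquad \operatorname{var}(A_t\mid\mathcal G_t)\ge\kappa .
$$

Its target is $\theta$, which is the effect of a unit change in treatment if there is no unmeasured confounding.

Write $V_t=A_t-\pi(W_t)$ and $U_t=Y_t-\mu(W_t)$. For a signed measure $\nu$, let $\nu(f)=\int f\,d\nu$ and let $|\nu|$ be its variation. Constants $c,C$ may change from line to line, but do not depend on the sample size or on the law within the model.

### 2.2 Sequential balancing weights

Put $\ell=\lceil s\rceil-1$. For a cube $T$, let $\phi_T$ be the vector of $D$ basis functions for polynomials of degree at most $\ell$, orthonormal under the uniform distribution on $T$ and zero outside $T$. We obtain all these bases by rescaling a single one whose first element is 1. Hence $1\le|\phi_T|\le B$ on $T$, where $B$ depends only on $d$ and $\ell$.

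Partition $[0,1]^d$ into $k$ congruent *coarse* cubes $Q$, and refine this partition into $N$ congruent *fine* cubes $T$. The Lebesgue projection onto coarse piecewise polynomials is

$$
\Pi f=\sum_Q\phi_Q^\top\, k\int_Q\phi_Q(w)f(w)\,dw .
$$

It satisfies $\|\Pi f\|_\infty\le B^2\|f\|_\infty$.

Let $I$ be a block of $b$ consecutive times. Give each fine cube a $D\times D$ matrix $\Gamma_T$, initially the identity. Go through $t\in I$ in order and, for the cube $T$ containing $W_t$, set

$$
\omega_t=\frac{\Gamma_T\phi_T(W_t)}{|\phi_T(W_t)|^2},\qquad
\Gamma_T\leftarrow\Gamma_T-\omega_t\phi_T(W_t)^\top . \tag{2}
$$

This is the decorrelation recursion of Deshpande et al. (2018), run separately in each cube and without regularization. The weight $\omega_t$ depends only on covariates and is $\mathcal G_t$-measurable. The *fine fit* of $Y$ on $I$ is

$$
\tilde\mu(w)=\sum_T\phi_T(w)^\top\sum_{t\in I:\,W_t\in T}\omega_tY_t ,
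$$

and the *coarse fit* is $\Pi\tilde\mu$. Fits of $A$ are defined in the same way. We write

$$
\tilde\mu=\mu+e+\xi,
$$

where $\xi$ is the fine fit of the residuals $U_t$ and $e$ is the remaining error.

## 3 Methodology

Under independence, the errors of fits computed on separate folds are independent. Under feedback they are not, since later covariates may be steered by earlier noise. Our first lemma separates the two parts of the error. The part $e$ can be influenced by feedback, but is very small. The part $\xi$ is larger, but is a martingale sum when tested against anything observed before the block.

For deterministic $x>0$, write $X\prec x$ if there is a $C$ such that $\operatorname{pr}\{|X|>x(\log b)^C\}=O(b^{-p})$ for every $p$, uniformly over the model. This relation is preserved by maxima over polynomially many terms that satisfy it uniformly.

**Lemma 1.** *Suppose that Assumptions 1 and 2 hold with $\beta\le\ell+1$, and let $N\asymp b/(\log b)^2$. Let $n_T$ be the number of $t\in I$ with $W_t\in T$. Then:*

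*(a) $\max_Tn_T\prec1$ and $\|e\|_\infty\prec N^{-\beta/d}$;*

*(b) if a signed measure $\nu$ is determined by the observations preceding $I$ and $\sum_T|\nu|(T)^2\prec v$, then $\nu(\xi)\prec v^{1/2}$;*

*(c) $\|\Pi\tilde\mu-\mu\|_\infty\prec k^{-\beta/d}+(k/N)^{1/2}$.*

The contraction argument behind part (a) is that of the randomized Kaczmarz method (Strohmer and Vershynin, 2009). Passing from balance on basis functions to balance on smooth functions is the usual step in the analysis of undersmoothed weights (Hirano et al., 2003; Ertefaie et al., 2020).

Now take four consecutive blocks $I_0,I_1,I_2,I_3$, each of length $b$. Let $p$ and $\hat\pi$ be the coarse fits of $A$ on $I_0$ and $I_2$, respectively. Let $\tilde\mu$ be the fine fit of $Y$ on $I_3$, and put $\hat\mu=\Pi\tilde\mu$. With all functions evaluated at $W_t$, define

$$
S=\sum_{t\in I_1}\Big\{(A_t-p)(Y_t-\hat\mu)-(\hat\pi-p)(\tilde\mu-\hat\mu)\Big\}. \tag{3}
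$$

Separate undersmoothed fits are used in double cross-fitting (Newey and Robins, 2018). Removing a nuisance term with later observations recalls the forward deviations of Arellano and Bover (1995). In (3), both the order of the blocks and the use of two resolutions matter. In particular, the fit $\hat\pi$ never multiplies an outcome that precedes it.

**Lemma 2.** *Suppose that Assumptions 1 and 2 hold with any $\alpha,\beta\in(0,\ell+1]$. Let $N\asymp b/(\log b)^2$ and $\zeta=k^{-\alpha/d}+(k/N)^{1/2}$. Then*

$$
S-\sum_{t\in I_1}V_tU_t\ \prec\ b\,k^{-(\alpha+\beta)/d}+b\,\zeta N^{-\beta/d}+b^{1/2}\big(\zeta+k^{-\beta/d}\big).
$$

The first term is the familiar product of approximation errors, which decreases with $k$. The second contains the price of feedback, $b(k/N)^{1/2}N^{-\beta/d}$, which increases with $k$. When $\alpha\le\beta$, the two balance at $k\asymp b^\gamma$, where

$$
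\gamma=\frac{d+2s}{d+2\alpha+2\beta},\qquad
\lambda=\frac{1-\gamma}{2}=\frac{\min(\alpha,\beta)}{d+2\alpha+2\beta}.
$$

Direct calculation gives $0<\lambda<1/4$ and

$$
r=\frac{\gamma(\alpha+\beta)}{d}=\frac sd+\lambda,\qquad
\frac{\gamma\min(\alpha,\beta)}{d}=\lambda\Big(1+\frac{2s}{d}\Big). \tag{4}
$$

Our main result shows that no estimator can improve on the exponent given by this balance.

**Theorem 1.** *Let $\mathcal R_n$ be the minimax expected absolute error, either for $\psi_n$ in the covariance model or for $\theta$ in the partially linear model. For every $\varepsilon>0$ there are $c,C>0$ such that, for all sufficiently large $n$,*

$$
c\big(n^{-1/2}+n^{-r-\varepsilon}\big)\ \le\ \mathcal R_n\ \le\ C\big\{n^{-1/2}+n^{-r}(\log n)^C\big\}.
$$

*In particular, $\mathcal R_n\asymp n^{-1/2}$ if $s(\alpha+\beta)>d^2/4$. If $s(\alpha+\beta)<d^2/4$, then $n^{1/2}\mathcal R_n$ diverges at a polynomial rate.*

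The lower bound compares independent data having a small effect with a mixture of feedback processes having no effect. The mixture uses correlated perturbations of the two regressions, as in Robins et al. (2009). Ordinarily, repeated observations in a coarse cube would expose these perturbations. We add much finer perturbations and let the covariate favour locations where they cancel what has been learned. Until a rare event occurs, the two experiments have exactly the same law. The construction works for every fixed $\sigma<1$, however close to one. All proofs are in the Supplementary Material.

## 4 Estimation

### 4.1 Cross-fitting along the series

To use almost every observation, put $t_0=\lceil n^{1/4}\rceil$. As long as $n-t_i\ge3t_0$, set

$$
b_i=\min\{t_i,\lfloor(n-t_i)/3\rfloor\},\qquad t_{i+1}=t_i+b_i .
$$

The block $I_1=\{t_i+1,\dots,t_{i+1}\}$ has room for one block of equal length before it and two after it. Compute (3) for this block with $b=b_i$ and

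$$
k^{1/d}=\lceil b^{\gamma/d}\rceil,\qquad
(N/k)^{1/d}=\Big\lceil\big\{b/(k\log^2b)\big\}^{1/d}\Big\rceil .
$$

Call the result $S_i$ and define $\hat\psi(A,Y)=n^{-1}\sum_iS_i$. If $\alpha>\beta$, exchange the roles of $A$ and $Y$ in (3), so that the fine fit is applied to the smoother regression. In either case, $\hat\psi$ is bilinear in the two response sequences.

**Theorem 2.** *Uniformly over the covariance model,*

$$
\mathbb E\Big|\hat\psi(A,Y)-\frac1n\sum_{t=1}^nV_tU_t\Big|\le C(\log n)^C\big(n^{-r}+n^{-1/2-\lambda}\big). \tag{5}
$$

*If $s(\alpha+\beta)>d^2/4$ and $n^{-1}\sum_t\operatorname{var}(V_tU_t\mid\mathcal G_t)$ converges in probability to a constant $\Sigma$, then $n^{1/2}(\hat\psi-\psi_n)$ converges in distribution to $\mathcal N(0,\Sigma)$.*

### 4.2 The partially linear coefficient

Let $\hat\theta$ be $\hat\psi(A,Y)/\hat\psi(A,A)$, truncated to $[-2,2]$ and set to zero if the denominator vanishes. Numerator and denominator use the same blocks, weights and assignment of roles.

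**Theorem 3.** *Uniformly over the partially linear model,*

$$
\mathbb E|\hat\theta-\theta|\le C\{n^{-1/2}+n^{-r}(\log n)^C\}.
$$

*If $s(\alpha+\beta)>d^2/4$, then, also uniformly,*

$$
n^{1/2}(\hat\theta-\theta)=\frac{n^{-1/2}\sum_tV_t\{Y_t-\theta A_t-g(W_t)\}}{n^{-1}\sum_tV_t^2}+o_p(1).
$$

The leading term is the scaled error of residual-on-residual regression with both regressions known.

### 4.3 Scope of the results

The tuning uses $\alpha$ and $\beta$, but not $L$, $\sigma$ or the feedback mechanism. Below the threshold, the bounds agree in the exponent but leave a factor $n^{o(1)}$ undetermined. On the boundary $s(\alpha+\beta)=d^2/4$ we obtain the root-$n$ rate up to a power of $\log n$, and we do not determine whether that factor is needed. The processes in the lower bound may depend on the distant past, so the theorem does not exclude faster rates under additional mixing assumptions.

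---

# Supplementary Material

## S1 Upper bounds: Proofs of Lemmas 1 and 2 and Theorems 2 and 3

Let the coefficients $c_t$ be $\mathcal G_t$-measurable. By Hoeffding's lemma, $\exp(x\sum c_tU_t-x^2\sum c_t^2/2)$ is a supermartingale for each real $x$. Therefore, for $x,v>0$,

$$
\operatorname{pr}\Big(\Big|\sum c_tU_t\Big|>xv^{1/2},\ \sum c_t^2\le v\Big)\le2\exp(-x^2/2).
$$

Taking $x=\log b$ shows that

$$
\sum c_t^2\prec v\quad\text{implies}\quad\sum c_tU_t\prec v^{1/2}. \tag{S1}
$$

The same holds with $V_t$ in place of $U_t$.

*Proof of Lemma 1.* (a) Since $\operatorname{pr}(W_t\in T\mid\mathcal F_{t-1})\le1/(\sigma N)$,

$$
\mathbb E\exp(n_T)\le\exp\{2b/(\sigma N)\}\le\exp(C\log^2b).
$$

Markov's inequality at level $\log^3b$ gives $\max_Tn_T\prec1$.

The update (2) multiplies $\Gamma_T$ on the right by the projection orthogonal to $\phi_T(W_t)$. It reduces the squared Frobenius norm $\|\Gamma_T\|_F^2$ by

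$$
\frac{|\Gamma_T\phi_T(W_t)|^2}{|\phi_T(W_t)|^2}=|\omega_t|^2|\phi_T(W_t)|^2\ge|\omega_t|^2 .
$$

This squared norm starts at $D$, so

$$
\sum_{t\in I:\,W_t\in T}|\omega_t|^2\le D. \tag{S2}
$$

By Assumption 2 and orthonormality, the expected reduction at time $t$, given $\mathcal F_{t-1}$, is at least

$$
\frac{\sigma}{B^2}\int_T|\Gamma_T\phi_T(w)|^2\,dw=\frac{\sigma}{NB^2}\|\Gamma_T\|_F^2 .
$$

At the end of the block we therefore have $\mathbb E\|\Gamma_T\|_F^2\le D\exp(-c\log^2b)$. In particular, $\|\Gamma_T\|_F\prec N^{-\beta/d}$.

By Taylor's theorem, $\mu=\phi_T^\top a_T+\mu_T$ on $T$, with $|a_T|\le C$ and $|\mu_T|\le CN^{-\beta/d}$. Summing (2) shows that $\sum_{W_t\in T}\omega_t\phi_T(W_t)^\top$ is the identity minus the final $\Gamma_T$. Hence, on $T$,

$$
e=-\phi_T^\top\Gamma_Ta_T+\phi_T^\top\sum_{t\in I:\,W_t\in T}\omega_t\mu_T(W_t)-\mu_T .
$$

By (S2), $\sum_{W_t\in T}|\omega_t|\le(Dn_T)^{1/2}\prec1$. This proves (a).

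(b) We have $\nu(\xi)=\sum_{t\in I}c_tU_t$, where $c_t=\nu(\phi_T)^\top\omega_t$ for the cube $T$ containing $W_t$. These coefficients are $\mathcal G_t$-measurable. By (S2), $\sum c_t^2\le DB^2\sum_T|\nu|(T)^2$. Now apply (S1).

(c) Write $\Pi\tilde\mu-\mu=(\Pi\mu-\mu)+\Pi e+\Pi\xi$. The first term is $O(k^{-\beta/d})$ in supremum norm, because $\Pi$ is bounded and reproduces coarse piecewise polynomials. The second is controlled by (a). Each coefficient of $\Pi\xi$ on $Q$ equals $\nu(\xi)$ for a deterministic $\nu$ supported on $N/k$ fine cubes, with $|\nu|(T)\le Bk/N$. By (b), each coefficient is $\prec(k/N)^{1/2}$. ∎

*Proof of Lemma 2.* Lemma 1 applies equally to fits of $A$, so

$$
\|p-\pi\|_\infty+\|\hat\pi-\pi\|_\infty\prec\zeta . \tag{S3}
$$

Put $\mu^\perp=\mu-\Pi\mu$, so that $\|\mu^\perp\|_\infty\le Ck^{-\beta/d}$. We have

$$
Y_t-\hat\mu=U_t+\mu^\perp-\Pi(e+\xi),\qquad
\tilde\mu-\hat\mu=\mu^\perp+(e+\xi)-\Pi(e+\xi).
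$$

Substitution in (3) gives $S-\sum V_tU_t=Z_1+Z_2-Z_3-Z_4$, where all sums run over $I_1$ and

$$
\begin{aligned}
Z_1&=\sum(\pi-p)U_t, & Z_2&=\sum(A_t-\hat\pi)\mu^\perp,\\
Z_3&=\sum(A_t-\hat\pi)\,\Pi(e+\xi), & Z_4&=\sum(\hat\pi-p)(e+\xi).
\end{aligned}
$$

For a signed measure $\nu$, define $\nu^\Pi$ by $\nu^\Pi(f)=\nu(\Pi f)$. Its density on $Q$ is $k\,\nu(\phi_Q)^\top\phi_Q$, so

$$
|\nu^\Pi|(T)\le B(k/N)\,|\nu(\phi_Q)|\qquad(T\subset Q). \tag{S4}
$$

By Lemma 1(a), the number of $t\in I_1$ with $W_t$ in a given coarse cube is $\prec N/k$.

*The term $Z_1$.* The function $p$ is determined before $I_1$. Thus (S1) and (S3) give $Z_1\prec b^{1/2}\zeta$.

*The term $Z_2$.* Write $\hat\pi=\Pi(\pi+e'+\xi')$ as in Section 2.2. Then

$$
Z_2=\sum V_t\mu^\perp+\sum(\pi-\Pi\pi-\Pi e')\mu^\perp-\nu^\Pi(\xi'),
$$

where $\nu$ puts mass $\mu^\perp(W_t)$ at $W_t$ for each $t\in I_1$. The first sum is $\prec b^{1/2}k^{-\beta/d}$ by (S1). The second is $\prec bk^{-(\alpha+\beta)/d}$ by Lemma 1(a). The measure $\nu$ is determined before $I_2$, and (S4) gives $|\nu^\Pi|(T)\prec k^{-\beta/d}$. By Lemma 1(b), the last term is $\prec N^{1/2}k^{-\beta/d}$.

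*The terms $Z_3$ and $Z_4$.* Let $\nu_3$ and $\nu_4$ put masses $A_t-\hat\pi(W_t)$ and $(\hat\pi-p)(W_t)$, respectively, at $W_t$ for $t\in I_1$. Both measures are determined before $I_3$, and

$$
Z_3+Z_4=(\nu_3^\Pi+\nu_4)(e+\xi).
$$

Split $A_t-\hat\pi=V_t+(\pi-\hat\pi)$. By (S1) and (S3),

$$
|\nu_3(\phi_Q)|\prec(N/k)^{1/2}+(N/k)\zeta\le2(N/k)\zeta .
$$

Hence $|\nu_3^\Pi|(T)\prec\zeta$ by (S4). Also $|\nu_4|(T)\prec\zeta$, by (S3) and Lemma 1(a). Parts (a) and (b) of Lemma 1 now give

$$
Z_3+Z_4\prec N\zeta N^{-\beta/d}+N^{1/2}\zeta .
$$

Since $N\le Cb$, the four bounds prove the lemma. ∎

*Proof of Theorem 2.* By symmetry, assume $\alpha\le\beta=s$. The tuning gives $k\asymp b^\gamma$ and $N\asymp b/\log^2b$. By (4), $\zeta+k^{-\beta/d}\le Cb^{-\lambda}\log b$. Lemma 2 then gives

$$
S_i-\sum_{t=t_i+1}^{t_{i+1}}V_tU_t\prec b_i^{1-r}+b_i^{1/2-\lambda}.
$$

By (S2), every fit on a block of length $b$ is bounded by $Cb^{1/2}$. The left side is thus bounded by a fixed power of $b_i$. The estimate therefore also holds for its expected absolute value, up to a factor $C(\log b_i)^C$.

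Each step of the recursion either doubles $t_i$ or multiplies $n-t_i$ by at most $5/6$, so there are $O(\log n)$ blocks. At most $4t_0=O(n^{1/4})$ times are omitted. Summing over blocks and using $\lambda<1/4$ proves (5).

Finally, $n^{-1}\sum V_tU_t-\psi_n$ is an average of bounded martingale differences. Its expected absolute value is $O(n^{-1/2})$. When $r>1/2$, the right side of (5) is $o(n^{-1/2})$, and the martingale central limit theorem gives the stated limit. ∎

*Proof of Theorem 3.* By bilinearity,

$$
\hat\psi(A,Y)-\theta\hat\psi(A,A)=\hat\psi(A,Y-\theta A).
$$

The pair $\{A,(Y-\theta A)/2\}$ satisfies Assumption 1 and has zero conditional covariance. Theorem 2 therefore gives

$$
\mathbb E\Big|\hat\psi(A,Y-\theta A)-\frac1n\sum_tV_t\{Y_t-\theta A_t-g(W_t)\}\Big|\le C(\log n)^C(n^{-r}+n^{-1/2-\lambda}).
$$

The summands here are bounded martingale differences.

For the denominator, apply Lemma 2 to the pair $(A,A)$, with both smoothness indices equal to $\alpha$ and the same $k$, $N$ and $\ell$. Each block error is $\prec b_i^{1-c}$ for some $c\in(0,1)$. Since $b_i\ge n^{1/4}$, the difference $\hat\psi(A,A)-n^{-1}\sum V_t^2$ tends to zero uniformly, outside an event of probability $O(n^{-1})$. Azuma's inequality and $\mathbb E(V_t^2\mid\mathcal G_t)\ge\kappa$ then show that $\hat\psi(A,A)\ge\kappa/2$ with probability $1-O(n^{-1})$.

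On that event, $|\hat\theta-\theta|\le(2/\kappa)|\hat\psi(A,Y-\theta A)|$. Elsewhere, $|\hat\theta-\theta|\le3$. This gives the risk bound. The truncation is inactive with probability tending to one, so the expansion follows when $r>1/2$. ∎

## S2 Lower bound: Proof of Theorem 1

The upper bound follows from Theorems 2 and 3.

For $\Delta\in[0,1)$, let $P_\Delta$ be the law of $n$ independent observations in which $W$ is uniform and

$$
\operatorname{pr}(A=a,Y=y\mid W)=(1+\Delta ay)/4,\qquad a,y\in\{-1,1\}. \tag{S5}
$$

This law belongs to both models, with $\pi=\mu=g=0$ and $\psi_n=\theta=\Delta$.

Suppose that $\bar P$ is a mixture of laws in the model, each with target zero. Le Cam's two-point inequality gives

$$
\mathcal R_n\ge\frac\Delta2\{1-\operatorname{TV}(P_\Delta,\bar P)\}. \tag{S6}
$$

First take $\bar P=P_0$ and $\Delta=n^{-1/2}/2$. The Kullback–Leibler divergence of $P_\Delta$ from $P_0$ is at most $n\Delta^2=1/4$, so Pinsker's inequality gives $\mathcal R_n\ge cn^{-1/2}$.

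Now fix $\varepsilon\in(0,1-\gamma)$. We construct a mixture with $\operatorname{TV}(P_\Delta,\bar P)\to0$ and $\Delta\asymp n^{-r-\varepsilon(\alpha+\beta)/d}$. Since $\varepsilon$ is arbitrary, this will complete the proof. We control the posterior by splitting it with auxiliary signals, a device from Aumann and Maschler (1995).

**Step 1: the regression functions.** Set

$$
K=\lceil n^{(\gamma+\varepsilon)/d}\rceil,\qquad K'=\lceil n^{(1+\varepsilon)/d}\rceil,\qquad\rho=(K/K')^s .
$$

Choose a smooth $\chi\ge0$, supported in $[-1,1]^d$, with $\sum_{j\in\mathbb Z^d}\chi(\cdot-j)^2=1$. Define $\chi_j(w)=\chi(Kw-j)$ for $j\in\{0,\dots,K\}^d$, and $\chi_i'(w)=\chi(K'w-i)$ for $i\in\{0,\dots,K'\}^d$. For a vector $z$ of signs, put

$$
h_z=\sum_jz_j\chi_j+\rho\sum_i(z_{i,+}+z_{i,-})\chi_i' .
$$

Call the indices $j$ coarse and the indices $(i,\pm)$ fine. Using $m$ for an index of either kind, write $h_z=\sum_mz_mf_m$, where $|f_m|\le1$.

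An index is *active* at $w$ if it corresponds to a corner of the cube containing $w$ in its own grid, with a fixed convention on boundaries. At every $w$ there are $q=3\cdot2^d$ active indices, of which $G=2^{d+1}$ are fine. Every other $f_m$ vanishes at $w$.

By scaling and bounded overlap, the Hölder norm of $h_z$ of order $a\in\{\alpha,\beta\}$ is at most $C\{K^a+\rho(K')^a\}\le2CK^a$. Set

$$
\delta=c_0K^{-\alpha},\qquad\eta=c_0K^{-\beta},\qquad\tau=\max(\delta,\eta).
$$

For a small constant $c_0$, we have $\delta h_z\in H(\alpha,L)$ and $\eta h_z\in H(\beta,L)$ for all $z$.

Fix an integer $R>(1+\varepsilon)/\varepsilon$. Choose a constant $u>0$ so small that $\bar u=3\cdot2^Ru$ satisfies

$$
\bar u\le\frac13,\qquad\Big(\frac{1-\bar u}{1+\bar u}\Big)^{2G}\ge\sigma . \tag{S7}
$$

Finally, put $v=1+2\rho^2(1-u^2)$ and $\Delta=\delta\eta v$. By (4), $\Delta$ has the required order. From now on $n$ is large enough that $K^d\le n$ and $8q\tau\le u$.

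**Step 2: the feedback mechanism.** Given $z$, observations are generated in rounds. Each round either produces one observation or is rejected. The *transcript* records all proposals, test results, labels and responses described below.

We maintain a vector $M$, computed from the transcript and initially zero. It will be the posterior mean of $z$ under independent uniform signs. Before each round, the mechanism *halts* permanently if either of the following holds:

(H1) some coarse index has $|M_j|>2^{-d}u\rho$;

(H2) some fine index has been active at $R$ earlier proposals.

Until it halts, a round has three parts.

1. Propose a uniform point $w$ and compute

$$
x=-\frac{\sum_j\chi_j(w)M_j}{2\rho\sum_i\chi_i'(w)},\qquad
x'=\Big\{u^2-x^2-\frac{1}{2\rho^2}\sum_j\chi_j(w)^2M_j^2\Big\}^{1/2}.
$$

Give each active fine index $(i,\pm)$ the target $M^*_{i,\pm}=x\pm x'$.

2. Test the $G$ active fine indices in a fixed order. Index $m$ passes with probability

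$$
\frac12\cdot\frac{1+z_mM_m^*}{1+z_mM_m}. \tag{S8}
$$

If it passes, replace $M_m$ by $M_m^*$. If it fails, replace $M_m$ by $2M_m-M_m^*$ and reject the round immediately.

3. If all tests pass, accept $w$ as the next covariate. Draw two labels $m,m'$ independently and uniformly from the $q$ active indices. Draw independent signs $A$ and $Y$ with respective means

$$
q\delta f_m(w)(z_m-M_m),\qquad q\eta f_{m'}(w)(z_{m'}-M_{m'}). \tag{S9}
$$

Update $M_m$ and $M_{m'}$ by Bayes' rule.

After halting, $M$ is frozen. Each uniform proposal is then accepted with probability $2^{-G}$, and $A,Y$ are independent signs with means $\delta h_z(w)$ and $\eta h_z(w)$.

Let $P^z$ be the law of the first $n$ accepted triples, with the rest of the transcript discarded. Let $\bar P$ be the average of $P^z$ over all $z$.

**Step 3: the mechanism is well defined and the posterior is a product.** We argue by induction over the updates before halting.

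Since $\sum_i\chi_i'\ge\sum_i(\chi_i')^2=1$ and (H1) has not occurred, $|x|\le u/2$. The last term in the definition of $x'$ has magnitude at most $u^2/8$. Thus $x'$ is real and $|M^*_m|\le2u$.

Suppose that the current posterior is the product law with mean $M$. By (S8), the joint probabilities of $z_m$ with a pass and with a failure are, respectively,

$$
\frac{1+z_mM^*_m}{4},\qquad\frac{1+z_m(2M_m-M^*_m)}{4}.
$$

Each test therefore passes with posterior predictive probability exactly $1/2$. After either result, the posterior is the product law with the stated new mean.

In part 3, the likelihood is a product of two factors, each depending on one sign. The posterior thus remains a product, including when $m=m'$. Each factor is proportional to a function within $2q\tau\le1/2$ of one, so it moves a posterior mean by at most $4q\tau$. Part 3 therefore moves any coordinate of $M$ by at most $8q\tau\le u$.

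It follows that a round in which a fine index is active changes $|M_m|$ to at most $2|M_m|+3u$. By (H2), $|M_m|\le3u(2^R-1)\le\bar u$ throughout. By (S7), the expression (S8) is then a valid probability. This completes the induction.

**Step 4: the posterior at an accepted point.** When all tests have passed, the active fine means equal their targets. Conditionally on the transcript at that moment,

$$
\mathbb E h_z(w)=\sum_j\chi_j(w)M_j+2\rho x\sum_i\chi_i'(w)=0. \tag{S10}
$$

By posterior independence,

$$
\mathbb E h_z(w)^2=1-\sum_j\chi_j(w)^2M_j^2+2\rho^2\{1-x^2-(x')^2\}=v. \tag{S11}
$$

**Step 5: every $P^z$ lies in both models and has target zero.** By (S10), $h_z(w)=\sum_mf_m(w)(z_m-M_m)$ at an accepted point. Averaging (S9) over the independent labels shows that $A$ and $Y$ are independent with means $\delta h_z(w)$ and $\eta h_z(w)$. This holds conditionally on $z$ and on the transcript up to acceptance, and it also holds after halting.

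Hence $\pi=\delta h_z$, $\mu=g=\eta h_z$ and $\psi_n=\theta=0$. The conditional variance of $A$ is at least $1-q^2\tau^2$, which exceeds $\kappa$ for large $n$.

It remains to check Assumption 2. Given $z$, the proposal and the earlier transcript, the acceptance probability lies in $[a_-,a_+]$, where

$$
a_\pm=2^{-G}\Big(\frac{1+\bar u}{1-\bar u}\Big)^{\pm G}.
$$

Condition on $z$ and the transcript through observation $t-1$. Let $\bar m$ be the expected number of further proposals up to and including the next acceptance. Summing over those proposals gives, for each Borel set $E\subset[0,1]^d$,

$$
a_-\bar m\operatorname{vol}(E)\le\operatorname{pr}(W_t\in E)\le a_+\bar m\operatorname{vol}(E).
$$

Taking $E=[0,1]^d$ gives $1/a_+\le\bar m\le1/a_-$. The conditional density therefore lies in $[a_-/a_+,\,a_+/a_-]$, which is contained in $[\sigma,1/\sigma]$ by (S7). Averaging over the unobserved part of the transcript preserves these bounds.

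**Step 6: before halting, the mixture agrees with $P_\Delta$.** Under the mixture, a proposal is accepted with conditional probability $2^{-G}$, whatever its location and the earlier transcript. By (S10) and (S11), the responses at an accepted point have conditional probabilities

$$
\tfrac14\,\mathbb E\big[\{1+a\delta h_z(w)\}\{1+y\eta h_z(w)\}\big]=\tfrac14(1+\Delta ay).
$$

Thus each round produces, with probability $2^{-G}$, a uniform covariate with responses distributed as in (S5), independently of the earlier transcript.

Consider the modified process that continues to do this after halting. Its first $n$ observations have law $P_\Delta$, and it can be coupled to agree with the original process until halting. Therefore

$$
\operatorname{TV}(P_\Delta,\bar P)\le\operatorname{pr}(\text{halting precedes the $n$th acceptance}),
$$

where the probability is taken under the mixture.

**Step 7: halting is unlikely.** With probability tending to one, $n$ acceptances occur within $n'=2^{G+1}n$ rounds. It suffices to consider these rounds.

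The proposals are independent and uniform, and a given fine index is active with probability at most $2^d(K')^{-d}$. The probability of (H2) is therefore at most

$$
2(K'+1)^d\{n'2^d(K')^{-d}\}^R\le Cn^{1+\varepsilon-\varepsilon R}\to0 .
$$

For a coarse index $j$, the posterior mean $M_j$, frozen at halting, is a martingale over rounds. Its increments are at most $8q\tau$ in absolute value, and they are nonzero with conditional probability at most $2^dK^{-d}$. Put

$$
\Lambda=\{8q\tau(n/K^d)^{1/2}\}^{-1}.
$$

The inequality $\exp(y)\le1+y+y^2$ for $|y|\le1$ gives, after $n'$ rounds,

$$
\mathbb E\exp(\pm\Lambda M_j)\le(1+2^d/n)^{n'}\le C .
$$

The probability of (H1) is thus at most $CK^d\exp(-2^{-d}u\rho\Lambda)$. The quantity $\rho\Lambda$ has the order of $n$ raised to the power

$$
-\frac{(1-\gamma)s}{d}+\frac{(\gamma+\varepsilon)\min(\alpha,\beta)}{d}-\frac{1-\gamma-\varepsilon}{2}
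=\varepsilon\Big\{\frac12+\frac{\min(\alpha,\beta)}{d}\Big\}>0,
$$

where the equality uses (4). Hence the probability of (H1) also tends to zero.

We conclude that $\operatorname{TV}(P_\Delta,\bar P)\to0$. By (S6), $\mathcal R_n\ge cn^{-r-\varepsilon(\alpha+\beta)/d}$ in both models, for every sufficiently small $\varepsilon>0$. This proves Theorem 1. ∎
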